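# Extremal Kerr black holes with scalar hair: existence and horizon structure

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that extremal Kerr black holes with scalar hair exist as asymptotically flat solutions of the Einstein–Klein–Gordon equations. For azimuthal index $m=1,2$ they branch off every scalar cloud of extremal Kerr. The construction is uniform in the temperature, so it also shows that these solutions are limits of smooth non-extremal hairy black holes. The extremal horizon has the near-horizon geometry of Kerr, but its regularity depends on the parity of the hair. On the fundamental branch the metric is continuous at the horizon and its curvature invariants are bounded, while tidal forces diverge. For parity-odd hair, constructed for $1\le m\le6$, the metric is $C^2$ at the horizon and tidal forces are finite.

## 1 Introduction

A rotating black hole can be in equilibrium with a massive complex scalar field of frequency $w$ and azimuthal index $m$ when $w=m\Omega_H$. Hod found such test fields, called clouds, on extremal Kerr [1], and Shlapentokh-Rothman proved their existence on subextremal Kerr [2]. Herdeiro and Radu included the backreaction numerically and obtained Kerr black holes with scalar hair (KBHsSH) [3,4]. The domain of existence in [4] has three boundaries: boson stars, Kerr black holes carrying a cloud, and extremal KBHsSH. The last two meet at Hod's solution.

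The extremal boundary is the least understood. It was computed in [4], where the Kretschmann scalar was found to be finite and the possibility of other pathologies was left open. The existence theorem of Chodosh and Shlapentokh-Rothman [5] requires a subextremal background and large $m$. Its extension to extremal Kerr is part of their fourth open problem. García and Salgado observed that extremal clouds generally have unbounded radial derivatives at the horizon [6], so it is not evident that their backreaction can be controlled.

Here we construct the corner of the domain of existence at Hod's solution, including the extremal edge, and determine the horizon regularity along that edge. The proof uses no numerical input.

Several ideas come from earlier work. We use the harmonic map formulation of the vacuum equations [7] and, as in [5], treat the field mass as an eigenvalue. The treatment of the constraints by Cauchy–Riemann equations is due to Wiseman [8]. Vacuum harmonic maps near extremal horizons were analysed in [9]. Diverging tidal forces with finite invariants were seen numerically for hairy AdS black holes in [10], and were related to near-horizon exponents for other extremal horizons in [11].

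Sections 2 and 3 give the equations and boundary conditions. Section 4 describes the clouds and states the theorem. Section 5 constructs the solutions, and Section 6 studies the extremal horizon. The appendices contain the Kerr data and the near-horizon expansions.

## 2 Action, ansatz and equations of motion

### 2.1 Action and ansatz

With $G=1$, the Lagrangian is $R/16\pi-|\nabla\Psi|^2-\mu^2|\Psi|^2$. In terms of the co-rotating angle $\tilde\varphi=\varphi-\Omega_Ht$, we take

$$
g=-\frac{\sigma^2}{X}dt^2+X(d\tilde\varphi+Vdt)^2+H(ds^2+d\theta^2),\qquad \Psi=\frac{\phi\,e^{im\tilde\varphi}}{\sqrt{8\pi}}. \tag{2.1}
$$

The five functions are real and depend on $s=\log r$ and $\theta$. The condition $w=m\Omega_H$ is built in. Below, $\nabla$ is the flat gradient in $(s,\theta)$, and

$$
\hat X=\frac{X}{\sin^2\theta},\qquad U=\mu^2+\frac{m^2}{X}-\frac{m^2XV^2}{\sigma^2}.
$$

### 2.2 Equations of motion

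The field equations consist of

$$\nabla^2\sigma=-2\sigma HU\phi^2, \tag{2.2a}$$

$$\nabla\cdot(X^2\sigma^{-1}\nabla V)=S:=4m^2HXV\phi^2/\sigma, \tag{2.2b}$$

$$\sigma^{-1}\nabla\cdot(\sigma\nabla\log X)+X^2\sigma^{-2}|\nabla V|^2=-2H(\mu^2+2m^2/X)\phi^2, \tag{2.2c}$$

$$\nabla^2\log(HX)+\tfrac12|\nabla\log X|^2+\tfrac12X^2\sigma^{-2}|\nabla V|^2=-\mathcal T, \tag{2.2d}$$

$$\sigma^{-1}\nabla\cdot(\sigma\nabla\phi)=HU\phi, \tag{2.2e}$$

where $\mathcal T=2|\nabla\phi|^2+2H(\mu^2+m^2/X+m^2XV^2/\sigma^2)\phi^2$, and of one complex constraint. With $\partial=\partial_s-i\partial_\theta$, the constraint is

$$
\mathcal C:=\partial^2\sigma-\partial\sigma\,\partial\log(HX)+\frac\sigma2(\partial\log X)^2-\frac{X^2}{2\sigma}(\partial V)^2+2\sigma(\partial\phi)^2=0. \tag{2.3}
$$

If (2.2) holds, then $G_{ab}-8\pi T_{ab}$ has only a trace-free $(s,\theta)$ block. The Bianchi identity then says that $\mathcal C$ is holomorphic in $s+i\theta$.

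## 3 Boundary conditions and quantities of interest

### 3.1 Boundary conditions

The exterior is $r>\varrho$, where $\varrho\ge0$. Put

$$
p=r-\varrho^2/r,\qquad x=r+\varrho^2/r,\qquad s_H=\log\varrho .
$$

Thus $\partial_sp=x$ and $\partial_sx=p$. The extremal case is $\varrho=0$, $s_H=-\infty$.

**Horizon.** We require $\sigma=V=0$. For $\varrho>0$, the functions $\sigma/p,X,H,V,\phi$ are even in $s-s_H$.

**Axis.** The functions $\sigma/\sin\theta,\hat X,H,V,\phi/\sin^m\theta$ are even about $\theta=0,\pi$. Conical singularities are absent if $H=\hat X$ there.

**Infinity.** The metric is asymptotically flat, $V\to\Omega_H$, and $\phi\to0$.

The metric is symmetric about the equator, and $\phi$ is either even or odd. We write $\mathcal O(r^a)$ for a bound that holds for all derivatives in $s$ and $\theta$.

### 3.2 Quantities of interest

The twist one-form has components $\omega_\theta=X^2V_s/\sigma$ and $\omega_s=-X^2V_\theta/\sigma$. The Komar angular momentum of a sphere is $\frac18\int_0^\pi\omega_\theta\,d\theta$. Its limits at the horizon and at infinity are $J_H$ and $J$. By (2.2b),

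$$
J=J_H+mQ,\qquad mQ=\tfrac18\iint S\,ds\,d\theta, \tag{3.1}
$$

where $Q$ is the Noether charge. We put $q=mQ/J$.

We use units $J_H=1$. A constant rescaling of the metric afterwards sets $\mu$ to any prescribed value. A subscript $0$ denotes the Kerr solution with $J=1$ and parameter $\varrho$, given in Appendix A.

## 4 The solutions

### 4.1 Kerr limit: scalar clouds ($q=0$)

On extremal Kerr $w=m/2$. Put $\nu^2=\mu^2-m^2/4$, with $\nu>0$. Let $\Lambda_l(\nu)$ and $S_l$, for $l\ge m$, be the eigenvalues and eigenfunctions of

$$
\mathcal A_\nu=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{m^2}{\sin^2\theta}+\nu^2(1+\cos^2\theta)-\frac32m^2 .
$$

The parity of $S_l$ is $(-1)^{l-m}$. By min–max, $\Lambda_l$ increases with $\nu$, and

$$
\nu^2\le\Lambda_l-l(l+1)+\tfrac32m^2\le2\nu^2. \tag{4.1}
$$

When $\Lambda_l>0$, define $\gamma_l>0$ by $\gamma_l(\gamma_l+1)=\Lambda_l$.

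The radial equation is

$$(r^2R')'=[\Lambda_l-2(m^2/4-\nu^2)r+\nu^2r^2]R.$$

Its solutions vanishing at both ends are Hod's clouds [1]:

$$
\phi=r^{\gamma_l}e^{-\nu r}L_n^{(2\gamma_l+1)}(2\nu r)S_l(\theta),\qquad \nu(\nu+n+1+\gamma_l)=\frac{m^2}4. \tag{4.2}
$$

Let $\Lambda_*$ be the lowest eigenvalue with the parity of the cloud, and $\gamma_*$ its exponent. Call the cloud *admissible* if $\Lambda_*>0$ and no other cloud with the same $m$ and parity has the same $\nu$.

**Lemma 1.** The following clouds exist and are admissible:

- (i) $m=1,2$, with any $l\ge m$ and $n\ge0$;
- (ii) $m\le6$, with $l=m+1$ and $n=0$.

Among these, $\gamma_*<1/2$ if $l=m$, and $\gamma_*>1$ if $l-m$ is odd.

*Proof.* By (4.1), $\Lambda_m>0$ for $m\le2$, and $\Lambda_{m+1}>2$ for $m\le6$. The left side of the quantisation condition increases with $\nu$, so there is exactly one root, and it satisfies $\nu<m/2$. In case (ii), $n+\gamma_l$ is strictly minimal in the odd class, which proves admissibility.

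In case (i), put $d_l=l-\gamma_l$ and $D_l=l(l+1)-\Lambda_l$. Then

$$d_l(2l+1-d_l)=D_l\in(m^2,\tfrac32m^2).$$

Hence $0<d_l<1$, unless $l=m=2$. Suppose clouds with indices $l$ and $l'\ge l+2$ share $\nu$. Then $d_l-d_{l'}$ is an integer, and (4.2) gives $\nu<m^2/(4l')$.

Outside the exceptional case, $d_l=d_{l'}=d$, and

$$
\frac{4m^2}{2l'+1}<4d\le D_{l'}-D_l\le\nu^2<\frac{m^2}{4l'^2},
$$

which is impossible. If $l=m=2$, then $\gamma_2<2\nu^2<1/8$ and $d_{l'}<3/4$. Thus $9/8<d_2-d_{l'}<2$, again impossible.

Finally, suppose $l=m\le2$ and $\gamma_m\ge1/2$. Then (4.2) gives $\nu<1/4$ for $m=1$, and $\nu\le1/2$ for $m=2$. In both cases (4.1) gives $\Lambda_m<3/4$, a contradiction. ∎

The restriction $m\le2$ is necessary for even admissible clouds. Every cloud has $\nu^2+\nu<m^2/4$, hence $4\nu^2<m^2-2m+2$. For $m\ge3$, the trial function $\sin^m\theta$ then gives

$$\Lambda_m\le m-\tfrac12m^2+\tfrac{10}9\nu^2<0.$$

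In particular, case (i) contains every nodeless cloud that vanishes at the extremal horizon.

### 4.2 Overview of the hairy solutions

**Theorem.** Fix an admissible cloud. There is a family of solutions of the Einstein–Klein–Gordon equations, labelled by $(\varrho,\epsilon)\in[0,\varrho_0]\times[0,\epsilon_0]$, with the following properties.

**(a)** The exterior is smooth, including the axis, and asymptotically flat. The scalar field decays exponentially. The family is continuous in $(\varrho,\epsilon)$ in the local smooth topology and analytic in $\epsilon$. It reduces to Kerr at $\epsilon=0$, and $\phi/\epsilon$ tends to the chosen cloud as $(\varrho,\epsilon)\to0$.

**(b)** The temperature $T_H$ is comparable to $\varrho$, and $q$ is comparable to $\epsilon^2$. For $\varrho>0$ the horizon is smooth and bifurcate. For any prescribed $\mu$, after rescaling, every pair $(T_H/\mu,q)$ in some rectangle $[0,T_1]\times[0,q_1]$ with $T_1,q_1>0$ is attained.

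**(c)** For $\varrho=0$, the near-horizon geometry is that of extremal Kerr, the horizon area is $8\pi J_H$, and all scalar curvature invariants are bounded. The metric extends continuously to a degenerate Killing horizon. Moreover $\phi=\mathcal O(r^\gamma)$, where $\gamma=\gamma_*(\nu)$ and $\nu^2=\mu^2J_H-m^2/4$.

**(d)** Suppose $\varrho=0$, $\epsilon>0$ and $l=m\in\{1,2\}$. Then $0<\gamma<1/2$. An ingoing equatorial null geodesic with tangent $k^a$ reaches $r=0$ in finite affine time, and along it

$$R_{ab}k^ak^b\sim C\,r^{2\gamma-2},\qquad C>0.$$

There is no $C^2$ extension in which this geodesic continues.

**(e)** Suppose $\varrho=0$ and the cloud has $\gamma_*>1$, as do all the odd clouds of Lemma 1. Then the metric is $C^2$ and $\Psi$ is $C^1$ up to and including the horizon.

## 5 Construction of the solutions

Let $\mu_c$ and $\nu_c$ be the parameters of the cloud, and write its profile as $\sin^m\theta\,f_c$. Fix $\alpha\in(0,1)$ and an irrational $\delta$ with

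$$0<\delta<\min(1/4,\gamma_*,\Lambda_*/4).$$

Constants below are independent of small $\varrho$ and $\epsilon$.

### 5.1 The reduced system

The unknowns are $\mathbf u=(j,b,u,y,z)$, $f$ and $\mu^2$. Here $j$ depends only on $s$. Set

$$
\sigma=\sigma_0e^b,\qquad X=X_0e^u,\qquad H=H_0e^{u+z},\qquad Y=Y_0+X_0\sin^2\theta\,y,
$$

$$
\phi=\epsilon\sin^m\theta\,e^{cz}f,\qquad c=\frac{m^2}{2m+1}.
$$

We define the twist and $V$ by

$$
\omega=dY+j\sin^3\theta\,d\theta+A\,ds,\qquad V=\int_{s_H}^s\frac{\sigma\omega_\theta}{X^2}\,ds',
$$

$$
A=\int_0^\theta(\bar S\sin^3\theta'-S)\,d\theta',\qquad \bar S=\frac34\int_0^\pi S\,d\theta .
$$

This is not circular, because $\omega_\theta$ does not contain $A$.

Write $E=\nabla\log X_0$, $B=\nabla Y_0/X_0$, $\operatorname{div}=\sigma_0^{-1}\nabla\cdot\sigma_0$, and

$$
\mathcal D_k=\partial_s^2+k\frac xp\partial_s,\qquad L_{k,d}=\mathcal D_k+\partial_\theta^2+d\cot\theta\,\partial_\theta .
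$$

We solve

$$j'-\bar S=0, \tag{5.1a}$$

$$L_{2,2}b+|\nabla b|^2+2HU\phi^2=0, \tag{5.1b}$$

$$L_{1,1}u+\nabla b\cdot(E+\nabla u)+\frac{|\omega|^2}{X^2}-|B|^2+2H\Big(\mu^2+\frac{2m^2}X\Big)\phi^2=0, \tag{5.1c}$$

$$\hat X_0\operatorname{div}\frac{\omega}{X_0^2}+\frac{\nabla(b-2u)\cdot\omega}{X_0\sin^2\theta}=0, \tag{5.1d}$$

$$\nabla^2(z+2u)+E\cdot\nabla u+\frac12\Big(|\nabla u|^2+\frac{|\omega|^2}{X^2}-|B|^2\Big)+\mathcal T=0, \tag{5.1e}$$

together with the Klein–Gordon equation. For $F=e^{cz}f$ and $v=V/p$, the latter reads

$$
L_{1,2m+1}F+\nabla b\cdot\nabla F+\Big[m\cot\theta\,b_\theta-m(m+1)-m^2\frac{H/\hat X-1}{\sin^2\theta}-\mu^2H+m^2H\hat Xe^{-2b}v^2\Big]F=0. \tag{5.2}
$$

We multiply (5.2) by $e^{-cz}(1+x)^{-2}$. We also require $f(P)=f_c(P)$ at a fixed exterior point $P$ where $f_c\ne0$.

Equation (5.1a) gives $d\omega=S\,ds\wedge d\theta$. Equation (5.1d) says $\nabla\cdot(\sigma\omega/X^2)=0$, and integrating it from the horizon gives $V_\theta=-\sigma\omega_s/X^2$. Therefore (5.1) and (5.2) imply (2.2).

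**Function spaces.** For a small constant $x_1$ chosen below, put

$$\varpi=\min\{(x/x_1)^\delta,(x/x_1)^{-3/4}\}.$$

The norm of $\mathcal W^k$ is the supremum, over unit intervals in $s$, of the local $C^{k,\alpha}$ norm divided by $\varpi$. The space $\mathcal S^k$ is defined in the same way, using unit balls of $(1+x)^2(ds^2+d\theta^2)$ and the weight $x^\delta e^{-\nu_cx/2}$. We take

$$
j'\in\mathcal W^0,\quad j(s_H)=0,\qquad \nabla b\in\mathcal W^1,\quad b(\infty)=0,\qquad u,y,z\in\mathcal W^2,\qquad f\in\mathcal S^2 .
$$

For $\varrho>0$, all unknowns are even across $s_H$. The functions $b,u,y,f$ are even about the poles. On $z$ we impose only $z=0$ at the poles. About the equator, $b,u,z$ are even, $y$ is odd, and $f$ has the parity of the cloud.

Even functions may be regarded as rotation-invariant functions in higher dimensions. Then $L_{k,d}$ is a regular elliptic operator, with $\theta$ the polar angle on $S^{d+1}$ and, near the horizon, $s-s_H$ the radius in $\mathbb R^{k+1}$. The Schauder estimates [12] therefore hold with uniform constants.

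**Lemma 2.** The left sides of (5.1) and of the rescaled (5.2) define an analytic map of $(\mathbf u,f,\mu^2,\epsilon^2)$ into $(\mathcal W^0)^5\times\mathcal S^0$. On bounded sets its first two derivatives are bounded uniformly in $\varrho$.

*Proof.* Sums, products and exponentials cause no difficulty. We check the integrals and singular factors, using the bounds in Appendix A.

1. The function $\omega_1=\omega_\theta/(\hat X_0\sin^3\theta)$ is bounded in $C^{1,\alpha}$ and is $O(x^{-3/4})$ at infinity. Since
$$v=p^{-1}\int_{s_H}^sp\,e^{b-2u}\omega_1\hat X_0^{-1}ds',$$
the function $(1+x)v$ is bounded in $C^{1,\alpha}$. For $\varrho>0$ it vanishes at $s_H$.

2. Every matter term in (5.1) is regular in $\phi/\sin\theta$ and $\nabla\phi$. It is $O(x^{2\delta})$ for small $x$ and decays exponentially at infinity. In particular $S/\sin^3\theta\in\mathcal W^1$.

3. The function $A$ vanishes at both poles. The identity
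$$\theta^{-4}\int_0^\theta g(\theta')\theta'^3d\theta'=\int_0^1g(t\theta)t^3dt$$
gives $A/\sin^4\theta\in\mathcal W^1$. This function vanishes at $s_H$, so its product with $x/p$ lies in $\mathcal W^0$.

4. In (5.1d), the contribution of $y$ to the first term is
$$L_{1,5}y+(4\sin^{-2}\theta-6-|E|^2-|B|^2)y,$$
whose coefficient is regular. The remaining divisions by $\sin\theta$ in (5.1) act on $\theta$-derivatives of even $C^{2,\alpha}$ functions.

5. In (5.2), the singular terms containing $z$ combine, by the choice of $c$, into
$$m^2\big[\cot\theta\,z_\theta-(e^z-1)/\sin^2\theta\big]f.$$
The bracket lies in $\mathcal W^0$, because $z/\sin\theta\in\mathcal W^1$ and $(\theta z_\theta-z)/\theta^2=\int_0^1t\,z_{\theta\theta}(t\theta)\,dt$. ∎

### 5.2 The linearised metric equations

**Lemma 3.** Let $k\in\{0,1,2\}$ and $\lambda(s)\ge0$. Assume $\lambda\ge1$ for $x\le x_1$, and everywhere if $k=0$. Let $h\ge0$ be $O(\varpi)$, and even across $s_H$ if $\varrho>0$. If

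$$\mathcal D_kh-\lambda h\ge-K\varpi$$

wherever $h>0$, then $h\le CK\varpi$.

*Proof.* We have

$$
\mathcal D_kx^a=a\big[k+1+(a-1)p^2/x^2\big]x^a,\qquad 0\le p/x\le1. \tag{5.3}
$$

Thus each branch $\varpi_i$ of $\varpi$ satisfies $(\mathcal D_k-\lambda)\varpi_i\le-\varpi_i/C$ where it is active. Also $(\mathcal D_k-\lambda)x^{-1/2}\le0$ everywhere.

For $\eta>0$, the ratio $h/(\varpi+\eta x^{-1/2})$ attains its maximum $K'$. At that point $h$ is touched from above by $K'(\varpi_i+\eta x^{-1/2})$, with $\varpi_i$ the active branch. Evenness covers a maximum at $s_H$. Hence $K'\le CK$. Let $\eta\to0$. ∎

**Lemma 4.** At $\epsilon=0$, $\mathbf u=0$, the derivative of (5.1) with respect to $\mathbf u$ is invertible, with uniformly bounded inverse.

*Proof.* The derivative is triangular in the order $j,b,(u,y),z$. Its diagonal entries are $\partial_s$, $L_{2,2}$, an operator $\mathcal J$, and $\nabla^2$. The first is invertible by definition.

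*The operator $\mathcal J$.* Put $\eta=y\sin^2\theta$, $\xi=u+i\eta$ and $D=\nabla-iB$. The vacuum equations are $\operatorname{div}E=-|B|^2$ and $\operatorname{div}B=E\cdot B$. Combining (5.1c) with $i\sin^2\theta$ times (5.1d) gives

$$
\mathcal J\xi=\sigma_0^{-1}D\cdot(\sigma_0D\xi)-\mathcal R\xi,\qquad \operatorname{Re}(\bar\xi\,\mathcal R\xi)=|uB-\eta E|^2 .
$$

Let $h(s)$ be the norm of $\xi$ in $L^2(\sin\theta\,d\theta)$. Since $|h'|\le\|D_s\xi\|$,

$$
h\,\mathcal D_1h\ge\operatorname{Re}\langle\mathcal J\xi,\xi\rangle+\int_0^\pi\big(|D_\theta\xi|^2+|uB_\theta-\eta E_\theta|^2\big)\sin\theta\,d\theta. \tag{5.4}
$$

At the extremal horizon use (A.2), and write $\xi=e^{i\beta}(\xi_\parallel+i\xi_\perp)$. The integral becomes

$$
\int_0^\pi\Big(\xi_\parallel'^2+\xi_\perp'^2+\frac{4\xi_\perp^2}{\sin^2\theta}\Big)\sin\theta\,d\theta\ \ge\ 2h^2,
$$

because $\xi_\parallel$ is odd about the equator. In general $E_\theta$ and $B_\theta$ differ from these horizon values by $O(x)$, uniformly in $\theta$. Choose $x_1$ so that the integral in (5.4) is at least $h^2$ for $x\le x_1$. It is nonnegative everywhere. Lemma 3 then gives $h\le C\varpi\|\mathcal J\xi\|_{\mathcal W^0}$, where target norms refer to the two components (5.1c) and (5.1d).

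Now apply the Schauder estimate, first to $u$ and then to $y$. The coupling of $y$ to the $u$-equation has lower order, and the coupling $u_\theta/\sin\theta$ in the $y$-equation is controlled by the first estimate. Interpolation with the bound on $h$ absorbs the lower norms. Thus

$$\|(u,y)\|_{\mathcal W^2}\le C\|\mathcal J\xi\|_{\mathcal W^0}.$$

The same argument applies along the straight segment from $\mathcal J$ to $\operatorname{diag}(L_{1,1}-2,L_{1,5}-6)$. That operator is invertible: solve Dirichlet problems on an exhaustion, using $\varpi$ as a barrier. The method of continuity proves that $\mathcal J$ is invertible.

*The other entries.* The argument applies to $\nabla^2$ with $k=0$, since its lowest Dirichlet angular eigenvalue is $1$. It applies to $L_{2,2}$ on functions of mean zero on $S^3$, where the lowest eigenvalue is at least $3$. For the mean, $L_{2,2}\bar b=\bar g$ is solved by

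$$\bar b'=p^{-2}\int_{s_H}^sp^2\bar g\,ds',\qquad \bar b(\infty)=0,$$

which satisfies the required bounds. ∎

### 5.3 The linearised scalar equation

Let $\mathcal K_\varrho$ be the rescaled operator (5.2) at $\mathbf u=0$, $\mu=\mu_c$. For $\varrho>0$, let $f_\varrho$ be $f_c$ multiplied by a cutoff which vanishes for $r\le\sqrt\varrho$ and equals one for $r\ge2\sqrt\varrho$. Put $f_0=f_c$.

On the support of $f_\varrho$, the coefficients of $\mathcal K_\varrho-\mathcal K_0$ are $O(\sqrt\varrho)$. The cutoff error is $O(\varrho^{(\gamma_l-\delta)/2})$ in $\mathcal S^0$. Therefore

$$\|\mathcal K_\varrho f_\varrho\|_{\mathcal S^0}\to0\qquad(\varrho\to0). \tag{5.5}$$

**Lemma 5.** For small $\varrho$, the operator

$$
(f,a)\longmapsto\big(\mathcal K_\varrho f-aH_0(1+x)^{-2}f_\varrho,\ f(P)\big)
$$

from $\mathcal S^2\times\mathbb R$ to $\mathcal S^0\times\mathbb R$ has a uniformly bounded inverse.

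*Proof.* We first show that, for a fixed compact annulus $\mathcal N$ and $\tau\ge0$ in any bounded interval,

$$
\|f\|_{\mathcal S^2}\le C\Big(\|(\mathcal K_\varrho-\tau)f\|_{\mathcal S^0}+\sup_{\mathcal N}|f|\Big). \tag{5.6}
$$

For small $x$, equation (A.3) and $0\le(x-2\varrho)/(x+2\varrho)\le1$ show that the angular operator is bounded below by $\mathcal A_{\nu_c}-O(x)\ge\Lambda_*/2$. Let $h$ be the $L^2(S^2)$ norm of $\sin^m\theta f$. It obeys

$$\mathcal D_1h-\tfrac12\Lambda_*h\ge-Cx^\delta\|(\mathcal K_\varrho-\tau)f\|_{\mathcal S^0}.$$

Since $2\delta<\Lambda_*/2$, comparison with $x^\delta+\eta x^{-1/2}$, as in Lemma 3, bounds $h/x^\delta$.

For large $x$, the zeroth-order coefficient is below $-\nu_c^2/2$. The weight of $\mathcal S^k$ is then a strict supersolution, and the pointwise maximum principle applies. Schauder estimates and interpolation complete (5.6).

Consequently $\mathcal K_\varrho-\tau$ is semi-Fredholm for all $\tau\ge0$. For large $\tau$ the weight is a global strict supersolution, so the operator is invertible. Hence $\mathcal K_\varrho$, and also the operator in the lemma, has index zero.

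Suppose the uniform bound fails. There are then $\varrho_i\to0$ and unit vectors $(f_i,a_i)$ whose images tend to zero. By (5.6), a subsequence converges locally to a nonzero $(f,a)$ with $f\in\mathcal S^2$ and

$$\mathcal K_0f=aH_0(1+r)^{-2}f_c,\qquad f(P)=0.$$

Apply Green's identity with the cloud. The boundary terms are $O(r^{1+2\delta})$ at the horizon and exponentially small at infinity. Thus

$$a\iint\sigma_0H_0\sin^{2m}\theta\,f_c^2\,ds\,d\theta=0,$$

and $a=0$. Each spheroidal component of $\sin^m\theta f$ is now a cloud with parameter $\nu_c$. Admissibility makes $f$ a multiple of $f_c$, and $f(P)=0$ gives $f=0$. This is a contradiction. ∎

### 5.4 The nonlinear solutions

At $\epsilon=0$, equations (5.1) do not involve $(f,\mu^2)$. By Lemmas 4 and 5, the full derivative at $(\mathbf u,f,\mu^2)=(0,f_\varrho,\mu_c^2)$ is triangular and uniformly invertible.

Lemma 2, equation (5.5) and the contraction principle now give a solution for all small $(\varrho,\epsilon)$. It is unique in a ball of fixed radius and analytic in $\epsilon^2$, and

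$$
\|\mathbf u\|\le C\epsilon^2,\qquad \|f-f_\varrho\|_{\mathcal S^2}+|\mu^2-\mu_c^2|\le C\epsilon^2+o(1)_{\varrho\to0}. \tag{5.7}
$$

It solves (2.2), so it is smooth away from the axis and horizon.

**The constraint.** Subtracting the Kerr constraint from (2.3) gives

$$
\begin{aligned}
e^{-b}\mathcal C={}&\partial\sigma_0\,\partial(2b-2u-z)+\sigma_0\Big\{\partial^2b+(\partial b)^2-\partial b\,\partial\log(HX)+\partial u\,\partial\log X_0\\
&+\tfrac12(\partial u)^2+\frac{(\omega_s-i\omega_\theta)^2}{2X^2}-\frac{(\partial Y_0)^2}{2X_0^2}+2(\partial\phi)^2\Big\}.
\end{aligned}
$$

Hence $\mathcal C$ is continuous up to the boundary, and $|\mathcal C|\le Cx\varpi$. Its boundary values are

$$
e^{-b}\mathcal C=\pm p\,z_\theta\quad(\theta=0,\pi),\qquad e^{-b}\mathcal C=-2i\varrho\sin\theta\,(2b-2u-z)_\theta\quad(r=\varrho>0). \tag{5.8}
$$

These are respectively real and imaginary. Schwarz reflection extends $\mathcal C$ to a holomorphic function of $\zeta=re^{i\theta}$ on $\mathbb C\setminus\{0\}$. It is $o(|\zeta|)$ at infinity and $o(|\zeta|^{-1})$ at zero, so it is constant. For $\varrho=0$ it tends to zero at the origin. For $\varrho>0$ it is both real and imaginary. In either case $\mathcal C=0$, and all Einstein equations hold.

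**Axis and infinity.** By (5.8), $z_\theta=0$ at the poles, so $z$ too extends evenly. We can now iterate the Schauder estimates in the order $j,b,u,y,z,f$. Each pass gains a derivative; for (5.1d), note that $v_s$ and $xv/p$ are as regular as $\omega_1$. All derivatives therefore obey the weighted bounds.

Since $z$ is smooth, even and zero at the poles, the axis is regular. At infinity, $V_s$ and $V_\theta$ are $\mathcal O(r^{-7/4})$, so $V$ tends to a constant $\Omega_H$. In the coordinates $(t,r,\theta,\varphi)$, the metric differs from Minkowski space by $\mathcal O(r^{-3/4})$ in Cartesian components. This suffices to define the ADM mass. The boundary values of $Y$ and $j$ give $J_H=1$.

**Non-extremal horizon.** By (5.8), the surface gravity

$$\kappa=\kappa_0\,e^{b-u-z/2}\big|_{s_H}$$

is constant and comparable to $\varrho$. Put $\varsigma=s-s_H$. Then $\sigma^2/X=\kappa^2H\varsigma^2(1+\varsigma^2g_1)$ and $V=\varsigma^2g_2$, with $g_1,g_2$ smooth and even. Both fields in (2.1) are therefore smooth in the Kruskal coordinates $\varsigma e^{\pm\kappa t}$.

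**Parameter space.** Along any convergent sequence of parameters, the uniform bounds give a locally smoothly convergent subsequence of solutions. If the limiting $\varrho$ is positive, we first translate $s$ to align the horizons. The integrals defining $V$ and $Q$ converge by domination, and uniqueness identifies the limit. This proves continuity.

By (3.1) and $V_0>0$, the ratio $Q/\epsilon^2$ has a positive limit at the corner. Thus $T_H/\mu$ vanishes on the side $\varrho=0$ and is positive on the opposite side. The same holds for $q$ and the side $\epsilon=0$. The Poincaré–Miranda theorem gives the rectangle in (b). Parts (a) and (b) are proved.

## 6 Physical properties of the extremal horizon

From now on $\varrho=0$.

### 6.1 Near-horizon geometry

As $r\to0$, we have $b=b_H+\mathcal O(r^\delta)$ for a constant $b_H$, and $j,u,y,z=\mathcal O(r^\delta)$. Equation (A.2) gives $V=\frac12e^{b_H}r(1+\mathcal O(r^\delta))$. With $\tau=e^{b_H}t/2$,

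$$
g=H\Big(-\frac{r^2d\tau^2}{\mathsf n^2}+\frac{dr^2}{r^2}+d\theta^2\Big)+X(d\tilde\varphi+r\mathsf k\,d\tau)^2, \tag{6.1}
$$

where $\mathsf n^2=\frac14H\hat Xe^{-2(b-b_H)}$ and $\mathsf k=2e^{-b_H}V/r$. Up to $\mathcal O(r^\delta)$,

$$
\mathsf n=\mathsf k=1,\qquad H=1+\cos^2\theta,\qquad \hat X=\frac4{1+\cos^2\theta}. \tag{6.2}
$$

Under $(r,\tau)\to(\lambda r,\tau/\lambda)$ with $\lambda\to0$, the metric thus converges smoothly to the Bardeen–Horowitz geometry [13]. Its curvature invariants are bounded, and the area is $2\pi\int\sqrt{HX}\,d\theta=8\pi$.

The coefficients of (5.2) differ by $\mathcal O(r^\delta)$ from those of $\partial_s^2+\partial_s-\mathcal A_\nu$, conjugated by $\sin^m\theta$. Finitely many applications of Lemma 7 in Appendix B, each gaining up to $\delta$ in decay, give

$$
\phi=\epsilon\big[c_\epsilon r^\gamma S_*(\theta)+\mathcal O(r^{\gamma+\delta'})\big],\qquad \delta'>0. \tag{6.3}
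$$

Here $S_*$ is the lowest eigenfunction of the given parity. The remainder bound is uniform in $\epsilon$.

### 6.2 Tidal forces

Let $l=m$. Then $c_0\ne0$ by (4.2). Local convergence to the cloud and the uniform remainder in (6.3) imply $c_\epsilon\to c_0$. Also $S_*(\pi/2)\neq0$, and $\gamma<1/2$ by Lemma 1 and continuity.

The ingoing equatorial null geodesic with unit energy and zero angular momentum satisfies

$$
\dot s=-\frac1\sigma\sqrt{\frac XH},\qquad \dot{\tilde\varphi}=-\frac{XV}{\sigma^2}.
$$

Both $\dot r$ and $r\dot{\tilde\varphi}$ tend to $-2e^{-b_H}$. The geodesic therefore reaches $r=0$ in finite affine time, and

$$
R_{ab}k^ak^b=2\dot\phi^2+2m^2\phi^2\dot{\tilde\varphi}^2\sim8e^{-2b_H}(\gamma^2+m^2)\,\epsilon^2c_\epsilon^2S_*(\pi/2)^2\,r^{2\gamma-2}.
$$

This is the trace of the tidal tensor. It is unbounded and not even integrable in the affine parameter, which proves (d).

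### 6.3 Ingoing coordinates

Let $\mathcal E^N$ consist of polynomials in $r$ of degree less than $N$, with smooth angular coefficients, plus remainders $\mathcal O(r^N)$. For non-integer $N$, such functions are $C^{\lfloor N\rfloor}$ up to $r=0$.

**Lemma 6.** Suppose $H,\hat X,\mathsf n,\mathsf k\in\mathcal E^N$ are regular on the axis and have the limits (6.2). Assume either $N=\delta$, or that $2<N<3$ and $n_1=\partial_r\mathsf n|_{r=0}$ is constant. Then (6.1) extends as a $C^{\lfloor N\rfloor}$ Lorentzian metric to a null boundary $r=0$, generated by $\partial_\tau$.

*Proof.* We first solve the eikonal equation approximately. Start with

$$h=-1/r+n_1\log r,\qquad e=|\nabla h|^2-\mathsf n^2/r^2,$$

taking $n_1=0$ in the first case. Add to $h$ an $s$-primitive of $-re/2$. Integrate from $r=0$ when the integral converges, and from $r=1$ otherwise.

Since $r\nabla h=(1,0)+\mathcal O(r^\delta)$, this improves $e=\mathcal O(r^a)$ to $e=\mathcal O(r^{a+\delta})$. In the first case the initial exponent is $-2+\delta$, and irrationality of $\delta$ prevents logarithms. In the second case the initial error lies in $\mathcal E^{N-2}$. The first correction is then $rh_1(\theta)+\mathcal O(r^{N-1})$, and later corrections are $\mathcal O(r^2)$. After finitely many steps, in either case,

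$$e=\mathcal O(r^3),\qquad r\nabla h\in\mathcal E^N.$$

Put $Z=r\nabla h\cdot\nabla$. The coefficients of $Z-\partial_s$ lie in $\mathcal E^N$ and vanish at $r=0$. Repeated integration from $r=0$ therefore produces $\Theta$ and $\chi$ with

$$Z\Theta=\mathcal O(r^4),\qquad Z\chi+\mathsf n^2\mathsf k=\mathcal O(r^4),$$

such that $\Theta-\theta$ and $\chi+s$ lie in $\mathcal E^N$ and vanish at $r=0$. At the poles, $h$ and $\chi$ are even and $\Theta-\theta$ is odd.

Use the coordinates $(\mathsf v,r,\Theta,\Phi)$, where $\mathsf v=\tau+h$ and $\Phi=\tilde\varphi+\chi$. From

$$
Hg^{-1}=-\frac{\mathsf n^2}{r^2}(\partial_\tau-r\mathsf k\,\partial_{\tilde\varphi})^2+\partial_s^2+\partial_\theta^2+\frac HX\partial_{\tilde\varphi}^2
$$

we find that $g^{\mathsf{vv}},g^{\mathsf v\Theta},g^{\mathsf v\Phi}$ are $\mathcal O(r^3)$, while

$$
Hg^{\mathsf vr}=rh_s,\qquad Hg^{rr}=r^2,\qquad Hg^{r\Theta}=r\Theta_s,\qquad Hg^{r\Phi}=r\chi_s .
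$$

The angular block is $(\Theta_s\partial_\Theta+\chi_s\partial_\Phi)^2-\mathsf n^2\mathsf k^2\partial_\Phi^2$, plus the push-forward of $\partial_\theta^2+(H/X)\partial_{\tilde\varphi}^2$. All these terms belong to $\mathcal E^N$ as tensors on the sphere. The change from $\theta$ to $\Theta$ preserves $C^{\lfloor N\rfloor}$ regularity. At $r=0$,

$$Hg^{-1}=2\partial_{\mathsf v}\partial_r+\partial_\Theta^2+(H/X)\partial_\Phi^2,$$

which is nondegenerate and makes $r=0$ null with generator $\partial_{\mathsf v}$. ∎

The Killing vector $\partial_{\mathsf v}$ is proportional to $\partial_t+\Omega_H\partial_\varphi$ and has squared norm $O(r^2)$. Lemma 6 with $N=\delta$ therefore completes (c).

When $\gamma>1$, Appendix B verifies the hypotheses with $2<N<3$. Moreover $\Psi=\phi\,e^{-im\chi}e^{im\Phi}/\sqrt{8\pi}$ is $\mathcal O(r^\gamma)$ and hence $C^1$. This proves (e) and completes the proof of the theorem. ∎

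For the odd clouds with $m=2,3,4$, inequality (4.1) gives $\Lambda_*>6$, so $\gamma>2$. In those cases both fields are $C^2$ and solve the equations classically on the horizon itself.

## 7 Conclusions and generalizations

We have constructed a two-parameter family of KBHsSH at each admissible extremal cloud, with one edge at zero temperature. The case $(n,l,m)=(0,1,1)$ is the corner found numerically in [4]. Its extremal members have a tidal singularity that curvature invariants do not detect. This singularity is not an unavoidable feature of extremal hair: the parity-odd solutions have a $C^2$ horizon.

The result is local in the amount of hair. It does not follow the extremal line to the spiral conjectured in [4], construct the interior, or address stability. For even hair with $m\ge3$, the lowest angular eigenvalue is negative at every cloud, so the corresponding mode does not decay down the throat. The zero-temperature limit of those families remains open.

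## Appendix A. The Kerr background

Define $M,a>0$ by $Ma=1$ and $M^2-a^2=4\varrho^2$. The Boyer–Lindquist radius is $R=M+x$, with horizon value $R_+=M+2\varrho$. Then

$$
\sigma_0=p\sin\theta,\qquad H_0=R^2+a^2\cos^2\theta,\qquad \Pi=(R^2+a^2)^2-a^2p^2\sin^2\theta,
$$

$$
\hat X_0=\frac\Pi{H_0},\qquad V_0=\Omega_0-\frac{2R}\Pi,\qquad Y_0=2(\cos^3\theta-3\cos\theta)-\frac{2a^2\cos\theta\sin^4\theta}{H_0}. \tag{A.1}
$$

Here $\Omega_0=a/(2MR_+)$ and $\kappa_0=\varrho/(MR_+)$. The functions

$$
\Big(\frac{H_0}{(1+x)^2}\Big)^{\pm1},\quad\Big(\frac{\hat X_0}{(1+x)^2}\Big)^{\pm1},\quad\frac{H_0/\hat X_0-1}{\sin^2\theta},\quad\frac{\partial_\theta Y_0}{\sin^3\theta},\quad\frac{\partial_sY_0}{\sin^4\theta}
$$

are smooth and even about the poles. All their derivatives are bounded uniformly in small $\varrho$.

At the extremal horizon define $\beta$ by $\tan(\beta/2)=\tan^2(\theta/2)$. Then

$$
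X_0=4\sin\beta,\quad Y_0=-4\cos\beta,\quad B_\theta=\beta',\quad E_\theta+iB_\theta=\frac{2e^{i\beta}}{\sin\theta},\quad E_s=B_s=0. \tag{A.2}
$$

With $w_0=m\Omega_0$, the scalar potential is

$$
H_0U_0=\Big(\frac m{\sin\theta}-aw_0\sin\theta\Big)^2+\mu^2H_0-w_0^2(R+R_+)^2\,\frac{x-2\varrho}{x+2\varrho}. \tag{A.3}
$$

## Appendix B. Asymptotic expansions

Consider on $r\le1$ an operator $\mathcal L=\partial_s^2+k\partial_s-\mathcal A$, where $k\ge0$ and $\mathcal A$ is one of the nonnegative self-adjoint angular operators above, restricted to the relevant parity. Call $\gamma_i>0$ a *root* if $\gamma_i(\gamma_i+k)$ is an eigenvalue of $\mathcal A$, with eigenfunction $S_i$.

**Lemma 7.** Suppose $h=\mathcal O(r^a)$ and $\mathcal Lh=\mathcal O(r^N)$, where $0<a<N$ and $N$ is not a root. Then

$$h=\sum_{a\le\gamma_i<N}c_ir^{\gamma_i}S_i+\mathcal O(r^N).$$

The coefficients and remainder are bounded linearly by the data, uniformly while $N$ stays away from the roots.

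*Proof.* Finitely many eigenvalues are below $N(N+k)$. For these components, use variation of constants. Let $h_\perp$ be the angular $L^2$ norm of the remaining part. It satisfies $h_\perp''+kh_\perp'-\lambda h_\perp\ge-Cr^N$ with $\lambda>N(N+k)$, and tends to zero as $r\to0$. The maximum principle gives $h_\perp\le C'r^N$. Local elliptic estimates give the derivative bounds. ∎

Now assume $\gamma>1$, and fix $2<N<\min(3,2\gamma)$. By (6.3), all matter terms in (5.1), as well as $j$ and $A/\sin^4\theta$, are $\mathcal O(r^{2\gamma})$.

**The function $b$.** We have $L_{2,2}(e^{b-b_H}-1)=\mathcal O(r^{2\gamma})$. The roots in the even class are $2,4,\dots$. Hence

$$b=b_H+r^2b_2(\theta)+\mathcal O(r^N).$$

**The functions $u,y$.** The change from $(u,y)$ to $(\xi_\parallel,\xi_\perp/\sin^2\theta)$ is smooth and invertible. In these variables, the horizon limit $\mathcal J_H$ of $\mathcal J$ is $\operatorname{diag}(L_{1,1},L_{1,5}-6)$. Its roots are $1,3,\dots$ in the first component and $2,4,\dots$ in the second.

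If $(u,y)=\mathcal O(r^a)$, equations (5.1c,d) give

$$
\mathcal J_H\xi=-\frac{2r^2b_2'}{\sin\theta}e^{i\beta}+\mathcal O\big(r^{\min(2a,\,a+1,\,N)}\big). \tag{B.1}
$$

Iterating Lemma 7 yields $\xi=c_1r\cos\theta\,e^{i\beta}+\mathcal O(r^a)$ for every $a<2$.

The linear term is a dilation of Kerr. Indeed, replacing $r$ by $\lambda r$ in $(X_0,Y_0,H_0)$ gives another vacuum solution near $r=0$. By (A.1), it differs from the original by

$$\xi=(\lambda-1)r\cos\theta\,e^{i\beta}+\mathcal O(r^2).$$

Choose $\lambda=1+c_1$, and redefine $u,y,z$ relative to this solution. Then $(u,y)=\mathcal O(r^a)$ for all $a<2$, and the error in (B.1) is $\mathcal O(r^N)$. The $r^2$ source lies in the first component, where $2$ is not a root. Therefore

$$(u,y)=r^2(u_2,y_2)(\theta)+\mathcal O(r^N).$$

**The function $z$.** Equation (5.1e) now reads $\nabla^2z=r^2g(\theta)+\mathcal O(r^N)$. The Dirichlet roots with equatorial symmetry are $1,3,\dots$. Thus

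$$z=c_2r\sin\theta+r^2z_2(\theta)+\mathcal O(r^N).$$

Since $z$ is smooth and even about the poles, $c_2=0$ and $z_2$ is even there.

It follows that $H,\hat X\in\mathcal E^N$, and the integral defining $V$ gives $\mathsf k\in\mathcal E^N$. Finally, $\Pi(\lambda r,\theta)=4+8\lambda r+\mathcal O(r^2)$, so

$$
\mathsf n^2=\tfrac14\Pi(\lambda r,\theta)\,e^{2u+z-2(b-b_H)}=1+2\lambda r+r^2n_2(\theta)+\mathcal O(r^N).
$$

Hence $\partial_r\mathsf n|_{r=0}=\lambda$ is constant, as Lemma 6 requires.
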